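\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\ima}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ty}{ty}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Soliton resolution for sine-Gordon]{Soliton resolution and stability of multi-solitons for the sine-Gordon equation in the energy space}
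\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove soliton resolution for the sine-Gordon equation (SG) for all data of finite energy. Every solution converges, uniformly in space, to an exact nonlinear superposition of at most countably many kinks and breathers, with explicit shifts. No decay, smallness or spectral hypothesis is made. We also prove that every $N$-soliton is orbitally stable in the energy space, with a linear bound that allows multiple eigenvalues, and asymptotically stable up to an error of quadratic size. This extends the theorem of Mu\~noz and Palacios on 2-solitons. An example shows that the dispersive remainder need not behave like a modified free wave.
\end{abstract}
\maketitle

\section{Introduction and Main results}

\subsection{The model}
We study real solutions of
\begin{equation}\label{sg}
\phi_{tt}-\phi_{xx}+\sin\phi=0,\qquad (t,x)\in\R^2,
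\end{equation}
with finite energy
\[
E=\int_\R\Big(\frac12\phi_t^2+\frac12\phi_x^2+1-\cos\phi\Big)dx .
\]
Such solutions are global and tend to multiples of $2\pi$ as $x\to\pm\infty$. We always normalize them by $\phi(t,-\infty)=0$. We write $\vec\phi=(\phi,\phi_t)$ and $\partial_\pm=\partial_t\pm\partial_x$. Long-time convergence will be measured in the uniformly local energy norm
\[
\|\vec\phi\|_{\ul}:=\sup_{y\in\R}\|\vec\phi\|_{(H^1\times L^2)(y,y+1)}\gtrsim\|\phi\|_{L^\infty(\R)} .
\]

\subsection{Multi-soliton solutions}
The basic solutions which do not disperse are the kink and the breather,
\[
4\arctan e^x,\qquad 4\arctan\Big(\frac\beta\alpha\,\frac{\sin\alpha t}{\cosh\beta x}\Big),\quad \alpha^2+\beta^2=1,\quad \alpha,\beta>0 .
\]
The breather has energy $16\beta$, so a solution of finite energy may contain infinitely many breathers. The solitons present in a solution are detected by the spectral problem
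\begin{equation}\label{U}
\chi_x=U\chi,\qquad U:=-\frac i4\big(\la\sigma_3+(\partial_+\phi)\sigma_2-\la^{-1}\Sigma_\phi\big),\qquad \Sigma_\phi:=\cos\phi\,\sigma_3+\sin\phi\,\sigma_1 ,
\end{equation}
where $\sigma_j$ are the Pauli matrices. Put $k=(\la-\la^{-1})/4$. For $\la$ in the upper half-plane $\C_+$, there are solutions $e^{\pm ikx}\psi_\pm$ of \eqref{U} with $\psi_-\to\ee_1$ as $x\to-\infty$ and $\psi_+\to\ee_2$ as $x\to+\infty$. Set $\Psi=(\psi_-,\psi_+)$ and $a=\det\Psi$. We will see in Section \ref{S2} that $a$ does not depend on $(t,x)$, and that
\begin{equation}\label{fact}
a=B_\La a_\nu,\qquad B_\La:=\prod_{\mu\in\La}b_\mu,\quad b_\mu(\la):=\frac{\la-\mu}{\la-\bar\mu},\quad a_\nu(\la):=\exp\Big(\frac i\pi\int_\R\frac{d\nu(s)}{s-\la}\Big).
\end{equation}
Here $\La\subset\C_+$ is the multiset of \emph{eigenvalues}, and $\nu$ is a finite, even, nonnegative measure, possibly singular. Moreover,
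\begin{equation}\label{trace}
E=E(\La)+\frac2\pi\int_\R(1+s^{-2})\,d\nu(s),\qquad E(\La):=4\sum_{\mu\in\La}(1+|\mu|^{-2})\ima\mu .
\end{equation}
If $\mu\in\La$ has multiplicity $m$, then at $(t,x)=(0,0)$ we have $\psi_-=\ga_\mu\psi_+$ modulo $(\la-\mu)^m$, for a unique invertible jet $\ga_\mu$. This is the \emph{norming constant}; it is a nonzero number if $m=1$. We call $(\La,\ga,\nu)$ the \emph{spectral data} of $\phi$. They are \emph{symmetric}: $\La=-\bar\La$ and $\ga^\star=\ga$, where $f^\star(\la):=\overline{f(-\bar\la)}$.

For each symmetric $(\La,\ga)$ with $E(\La)<\infty$ there is exactly one solution with data $(\La,\ga,0)$ (Section \ref{S3}). We denote it by $S_{\La,\ga}$. If $\La$ has $N$ points, it is an explicit \emph{$N$-soliton}, and an eigenvalue $\mu$ travels with velocity
\[
v(\mu):=\frac{1-|\mu|^2}{1+|\mu|^2}.
\]
The classical examples (see \cite{FT}) are the following.
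\begin{enumerate}
\item $\La=\{i\kappa\}$ gives the kinks and antikinks.
\item $\La=\{\pm\alpha+i\beta\}$ gives the breather, and $\La=\{i\kappa,i/\kappa\}$, $\kappa\ne1$, gives the 2-kink and the kink-antikink.
\item $\La=\{i,\pm\alpha+i\beta\}$ gives the wobbling kinks.
\end{enumerate}
If $\La$ is infinite, $S_{\La,\ga}$ is a limit of $N$-solitons, uniformly on $\R^2$.

\subsection{Main results}
Mu\~noz and Palacios \cite{MP} proved that the three 2-solitons in item (2) are orbitally stable in $H^1\times L^2$. Our first theorem describes the long-time behavior of every solution in the energy space, whether or not it starts near a soliton.

\begin{thm}[Soliton resolution in the energy space]\label{T1}
Let $\phi$ be a finite-energy solution of \eqref{sg}, with spectral data $(\La,\ga,\nu)$. With the convention $\sgn0=0$, define
\begin{equation}\label{gplus}
\ga^+_\mu(\la):=\ga_\mu(\la)\exp\Big(\frac i\pi\int_\R\frac{\sgn(|\mu|-|s|)}{s-\la}\,d\nu(s)\Big),\qquad S^+:=S_{\La,\ga^+}.
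\end{equation}
Then
\[
\lim_{t\to+\infty}\|\vec\phi(t)-\vec S^+(t)\|_{\ul}=0 .
\]
Moreover, $\|\vec\phi(t)\|_{\ul}\to0$ if and only if $\phi$ has no eigenvalues.
\end{thm}

Reversing time gives the corresponding statement as $t\to-\infty$. The limit splits according to velocities.

\begin{cor}[Decoupling]\label{C1}
Let $\La^\rho:=\{\mu\in\La:|\mu|=\rho\}$ and
$\ga^{\out}_\mu:=\ga^+_\mu\prod_{|\mu'|<|\mu|}b_{\mu'}\prod_{|\mu'|>|\mu|}b_{\mu'}^{-1}$, where $\mu'$ runs over $\La$. Then
\[
\lim_{t\to+\infty}\Big\|\vec\phi(t)-\sum_{\rho}\vec S_{\La^\rho,\ga^{\out}}(t)\Big\|_{\ul}=0,
\]
and the series converges in $W^{1,\infty}(\R^2)$.
\end{cor}

When $\La^\rho$ is one simple point or one simple pair, the corresponding term is an exact kink, antikink or breather. Our second theorem concerns stability. Let $\mathcal M_\La$ be the set of the states $\vec S_{\La,\ga}(0)$, with $\ga$ arbitrary.

\begin{thm}[Stability of $N$-solitons in the energy space]\label{T2}
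Let $N\ge0$ and let $\mathcal K\subset\C_+$ be compact. There are $C_0,\eta_0>0$ with the following property. Let $S$ be an $N$-soliton with eigenvalues $\La_0\subset\mathcal K$, not necessarily distinct, and let $\phi$ be a solution with
\[
\|\vec\phi(0)-\vec S(0)\|_{H^1\times L^2}\le\eta,\qquad 0<\eta\le\eta_0 .
\]
\begin{enumerate}
\item There is an $N$-soliton $\widetilde S$ such that
\[
\sup_{t\in\R}\|\vec\phi(t)-\vec{\widetilde S}(t)\|_{H^1\times L^2}\le C_0\eta .
\]
The monic polynomials whose roots are the eigenvalues $\widetilde\La$ of $\widetilde S$, respectively $\La_0$, have coefficients within $C_0\eta$ of each other.
\item There is an $N$-soliton $S_*$ with eigenvalues $\widetilde\La$ such that
\[
\limsup_{t\to+\infty}\|\vec\phi(t)-\vec S_*(t)\|_{\ul}\le C_0\eta^2 .
\]
The limit is zero if $\phi$ has no eigenvalues other than $\widetilde\La$.
\item If the points of $\La_0$ are distinct, then $\sup_t\dist_{H^1\times L^2}(\vec\phi(t),\mathcal M_{\La_0})\le C_0\eta$. Here $C_0,\eta_0$ also depend on the separation of these points.
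\end{enumerate}
\end{thm}

\begin{rem}
In (3), the positions and phases of the approximating profile can be taken affine in $t$, with slopes within $O(\eta)$ of those of $S$. For $N=2$ this contains the main theorem of \cite{MP}. The exponent in (2) cannot be improved: take $N=0$ and a breather with $\beta\sim\eta^2$.
\end{rem}

Orbital stability of the kink goes back to Henry, Perez and Wreszinski \cite{HPW}. Hoffman and Wayne \cite{HW} reproved it with the B\"acklund transformation (BT), which is also the tool of \cite{MP}. For cubic NLS and mKdV, Koch and Tataru \cite{KT} proved uniform stability of all multi-solitons, including multiple eigenvalues. Part (1) of Theorem \ref{T2} is the SG counterpart of their result. The scheme of removing and restoring a whole group of eigenvalues is taken from their work.

The closest result to Theorem \ref{T1} is due to Chen, Liu and Lu \cite{CLL}. They proved soliton resolution for generic data in the weighted space $H^{2,s}_{\sin}\times H^{1,s}$, $s>1/2$, together with asymptotics for the radiation. They also obtained local asymptotic stability in weighted energy spaces. Asymptotic stability of the kink under weighted perturbations is proved in \cite{LS,KY,CL}. Without weights, the results we know of need parity assumptions: see \cite{KMM} for the vacuum and \cite{AMP} for the kink. We give no rate of convergence, but we remove the weights, the symmetries and the genericity. For recent results of a related kind on the Benjamin--Ono equation, obtained by different methods, see \cite{GGM,BKV}.

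One might hope to strengthen Theorem \ref{T1} by identifying the remainder, in the global energy norm, with a free Klein--Gordon wave corrected by a logarithmic phase. The energy of such a wave has an absolutely continuous limiting distribution in the variable $x/t$. The next result shows that this stronger statement is false.

\begin{prop}[Radiation with a single velocity]\label{P1}
For each $E_0>0$ there is a solution of energy $E_0$ such that $\|\vec\phi(t)\|_{\ul}\to0$ and, for every $\varepsilon>0$, the energy contained in $\{|x|\ge\varepsilon t\}$ tends to zero as $t\to+\infty$.
\end{prop}

The example is an SG analogue of the infinite-order NLS solutions of Bilman, Ling and Miller \cite{BLM,BM}.

Let us describe the proofs. As in \cite{MP}, we descend by BT to a simpler solution, follow it in time, and ascend again. We use the unitary dressing matrices of Zakharov and Shabat \cite{ZS}, which never become singular, so no exceptional times appear. The main new step is Proposition \ref{key}, which shows that $\Psi$ becomes diagonal for large times when there are no eigenvalues. The idea of studying limits of such functions by potential theory is inspired by Remling's work \cite{Rem}. The diagonal limit generalizes the scalar factor of Deift and Zhou \cite{DZ}. Away from the two stationary points of the phase, the maximum principle suffices. Atoms of $\nu$ at these points need a separate argument, based on a Wronskian in the spectral parameter.

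\subsection*{Organization of this article}
Section \ref{2x} collects the spectral preliminaries, and Section \ref{S3} constructs the BT and the multi-solitons. Section \ref{S4} treats solutions without eigenvalues. Theorem \ref{T1}, Corollary \ref{C1} and Proposition \ref{P1} are proved in Section \ref{S5}, and Theorem \ref{T2} in Section \ref{S6}.

\section{Preliminaries}\label{S2}\label{2x}

\subsection{Well-posedness and Lax pair}
We use the following standard facts (see e.g. \cite{DG,MP}). Equation \eqref{sg} is globally well-posed in $H^1_\loc\times L^2_\loc$, and a solution means an element of $C(\R;H^1_\loc\times L^2_\loc)$. If $E$ is finite at one time, it is conserved, and $\phi$ converges as $x\to\pm\infty$, locally uniformly in $t$, to constants in $2\pi\Z$.

Put $J\phi:=(e^{i\phi}-1,\partial_+\phi,\partial_-\phi)$, so that $\|J\phi\|_{L^2}^2\simeq E$. By continuity and our normalization,
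\[
\|e^{i\phi}-e^{i\tilde\phi}\|_{L^\infty}\le1\quad\Longrightarrow\quad|\phi-\tilde\phi|\le2|e^{i\phi}-e^{i\tilde\phi}| .
\]
States of bounded energy are uniformly H\"older continuous. Hence a small bound on $J\phi-J\tilde\phi$ in $L^\infty$, $L^2$ or uniformly local $L^2$ gives the corresponding bound on $\vec\phi-\vec{\tilde\phi}$. We use this without comment.

Let
\[
V_+:=-\frac i2(\la\sigma_3+w\sigma_2),\qquad V_-:=-\frac i{2\la}\Sigma_\phi .
\]
A direct computation shows that
\begin{equation}\label{zc}
\partial_-V_+-\partial_+V_-+[V_+,V_-]=0\ \text{ for all }\la\quad\Longleftrightarrow\quad w=\partial_+\phi,\quad\partial_-w=-\sin\phi .
\end{equation}
From now on $w=\partial_+\phi$, so $U=(V_+-V_-)/2$. Given a solution, define $\Phi(t,x;\la)$ by $\Phi(0,0)=I$, integrating $\partial_-\Phi=V_-\Phi$ up to $(t,-t)$ and then $\Phi_x=U\Phi$. Then $\partial_\pm\Phi=V_\pm\Phi$. For smooth solutions this follows from \eqref{zc}, and in general by approximation. The matrix $\Phi$ belongs to $C(\R;H^1_\loc)\cap C^1(\R;L^2_\loc)$. It is holomorphic in $\la\neq0$, invertible, unitary for real $\la$, and $\Phi^\star=\Phi$. For $\phi=0$ we have $\Phi=e^{-i\Theta\sigma_3}$, where
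\begin{equation}\label{Theta}
\Theta:=\frac14\Big((t+x)\la+\frac{t-x}\la\Big),\qquad \ima\Theta=(x-v(\la)t)\ima k .
\end{equation}

\subsection{Jost solutions}
For $\tau\ge1$ let $\varkappa=(\tau+\tau^{-1})/2$ and $M_\tau w:=\varkappa\int_0^\infty e^{-\varkappa y}w(\cdot-y)\,dy$.

\begin{lem}[Jost solutions]\label{jost}
Let $\phi$ have finite energy. The functions $\psi_\pm$ exist, are unique, are holomorphic in $\la\in\C_+$, and $\Psi^\star=\Psi$. Moreover:
\begin{enumerate}
\item $0<|\psi_\pm|\le1$ and $|\partial_x\log|\psi_\pm||\le2\ima k$.
\item For $\la$ in a compact set, the off-diagonal entries of $\Psi$ are $O(E^{1/2})$ in $L^2_x\cap L^\infty_x$, and the diagonal entries are $1+O(E)$.
\item As $\tau\to\infty$, uniformly in $(t,x)$, we have $\Psi(i\tau)\to I$ and
\begin{equation}\label{large}
4\tau\big(1-\Psi_{11}(t,x;i\tau)\big)=\int_{-\infty}^x\Big(1-\cos\phi+\frac12wM_\tau w\Big)+O(\tau^{-1}).
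\end{equation}
\item $a=\lim_{x\to+\infty}\Psi_{11}$ does not depend on $t$, and
\begin{equation}\label{evol}
\Psi(t,x)e^{-i\Theta\sigma_3}=\Phi(t,x)\Psi(0,0).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
We treat $\psi_-=(f,g)$; the case of $\psi_+$ is symmetric. The equation reads
\begin{equation}\label{fg}
f_x=df+qg,\qquad g_x=(2ik-d)g+rf,
\end{equation}
\[
d=\frac{i(\cos\phi-1)}{4\la}\in L^1,\qquad q=-\frac w4+\frac{i\sin\phi}{4\la}\in L^2,\qquad r=\frac w4+\frac{i\sin\phi}{4\la}\in L^2 .
\]
Insert $g(x)=\int_{-\infty}^xe^{2ik(x-y)-\int_y^xd}\,rf\,dy$ into the first equation. This gives a Volterra equation $f(x)=1+\int_{-\infty}^xK(x,y)f(y)\,dy$ with
\begin{equation}\label{volt}
\int\sup_{x>y}|K(x,y)|\,dy\le\|d\|_1+\frac{e^{\|d\|_1}\|q\|_2\|r\|_2}{2\ima k}.
\end{equation}
Its iteration series converges. Thus $f$ is bounded, has a limit at $+\infty$, and is holomorphic in $(\la,d,q,r)$, while $g\to0$ at $\pm\infty$. If two solutions of \eqref{U} are $O(|e^{-ikx}|)$ at $-\infty$, their constant Wronskian vanishes. So they are proportional, which gives uniqueness. Since $U^\star=U$, we get $\Psi^\star=\Psi$.

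The Hermitian part of $U$ has norm at most $\ima k$. Hence $-2\ima k\le\partial_x\log|\psi_-|\le0$, which is (1). Young's inequality in
\[
g(x)=\int_{-\infty}^xe^{2ik(x-y)}(rf-dg)\,dy,
\]
followed by integration of $f_x$, gives (2).

For $\la=i\tau$ we have $2ik=-\varkappa$, and the same formulas give $\|g\|_\infty=O(\tau^{-1/2})$, $\|g\|_2=O(\tau^{-1})$ and $f=1+O(\tau^{-1})$. Then $g=M_\tau w/(4\varkappa)+O_{L^2}(\tau^{-2})$, and integrating $f_x$ yields \eqref{large}.

Finally, $\Phi(t,\cdot)\psi_-(0,0)$ solves \eqref{U} at time $t$. Integrate $\partial_-\Phi=V_-\Phi$ from $(0,x+t)$ to $(t,x)$. As $x\to-\infty$, $V_-\to-i\sigma_3/(2\la)$ uniformly on this segment. So the solution equals $e^{-ik(x+t)-it/(2\la)}(\ee_1+o(1))=e^{-i\Theta}(\ee_1+o(1))$. This proves \eqref{evol}, and $\det\Phi=1$ completes the proof of (4).
\end{proof}

\subsection{Conserved quantities}
Let $e_\pm:=\frac12(\partial_\pm\phi)^2+1-\cos\phi$ and $E_\pm:=\int e_\pm$, so $E=(E_++E_-)/2$. The reflection $\phi(t,x)\mapsto\phi(t,-x)$ exchanges $E_+$ and $E_-$, and replaces $a(\la)$ by $\pm a(-1/\la)$. Indeed, if $\chi$ solves \eqref{U}, then $(\sigma_1e^{i\phi\sigma_2/2}\chi)(-x)$ solves the reflected problem at $-1/\la$. We write $\PP\nu(\la)=\frac1\pi\int\frac{\ima\la}{|s-\la|^2}d\nu(s)$, so that $|a_\nu|=e^{-\PP\nu}$.

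\begin{lem}[Trace formula]\label{ltrace}
Identities \eqref{fact} and \eqref{trace} hold, and $\nu(\{0\})=0$. Furthermore,
\begin{equation}\label{equi}
\lim_{\tau\to\infty}\sup_{t\in\R}\|(1-M_\tau)\partial_\pm\phi(t)\|_{L^2}=0 .
\end{equation}
\end{lem}

\begin{proof}
By Plancherel, $\int w(1-M_\tau)w=\|(1-M_\tau)w\|_2^2$. So \eqref{large} gives, uniformly in $t$,
\[
4\tau(1-a(i\tau))=E_+-\tfrac12\|(1-M_\tau)w(t)\|_2^2+O(\tau^{-1}).
\]
Hence $-4\tau\log|a(i\tau)|\to E_+$, the quantity $E_+$ is conserved, and \eqref{equi} holds for $\partial_+\phi$. (This route to equicontinuity follows Killip and Vi\c san \cite{KV}.) By reflection, $-4\tau\log|a(i/\tau)|\to E_-$ and \eqref{equi} holds for $\partial_-\phi$.

Since $|a|\le1$, we have $|a|\le|B_{\La'}|$ for each finite $\La'\subset\La$. As $-\tau\log|b_\mu(i\tau)|\to2\ima\mu$, we get $8\sum\ima\mu\le E_+$, and similarly $8\sum|\mu|^{-2}\ima\mu\le E_-$. Thus $B_\La$ converges. By Herglotz' theorem, $-\log|a/B_\La|=c\ima\la+\PP\nu$ with $c\ge0$. Evaluate at $i\tau$ and $i/\tau$, and use dominated convergence for the sums and monotone convergence for the integrals. This gives $c=0$ and
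\[
E_+=8\sum\ima\mu+\frac4\pi\nu(\R),\qquad E_-=8\sum\frac{\ima\mu}{|\mu|^2}+\frac4\pi\int\frac{d\nu}{s^2}.
\]
The unimodular constant in \eqref{fact} is $1$ because $a(i\tau)\to1$.
\end{proof}

\section{B\"acklund transformations and multi-soliton profiles}\label{S3}

\subsection{Definitions}
Fix a symmetric multiset $\La\subset\C_+$ with $N$ points, and let $B=B_\La$. In this subsection and the next, constants depend only on $N$ and on a compact subset of $\C_+$ containing $\La$.

Let $\A=\bigoplus_\mu\A_\mu$ be the $N$-dimensional algebra of holomorphic germs near $\La$, modulo multiples of $B$. Each class has a unique representative $p(\la)/\prod_\La(\la-\bar\mu)$ with $p$ a polynomial of degree less than $N$. We give $\A$ and $\A^2$ the $L^2(\R)$ inner product of these representatives. If $\mathcal C\subset\C_+$ is a fixed circle around the compact set, Hermite's interpolation formula shows that multiplication by a function $u$, holomorphic in $\C_+$, satisfies
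\begin{equation}\label{herm}
\|u\|_{\A\to\A}\le C\int_{\mathcal C}|u|\,|d\la| .
\end{equation}

A \emph{line} is a subspace $\LL=\A h\subset\A^2$ with $h(\mu)\neq0$ for all $\mu\in\La$. It has dimension $N$, and its orthogonal projection $\Pi_\LL$ depends smoothly on $h$. For an invertible linear map $T$ of $\A^2$,
\begin{equation}\label{gap}
\|\Pi_{T\LL}-\Pi_\LL\|=\|(1-\Pi_\LL)\Pi_{T\LL}\|\le\|T^{-1}\|\,\|(1-\Pi_\LL)T\Pi_\LL\| .
\end{equation}
An \emph{elementary factor} at $\mu$ is a matrix $I+(b_\mu-1)P$, where $P$ is an orthogonal projection of rank one in $\C^2$. It is unitary for real $\la$, and its adjugate is again an elementary factor.

\begin{lem}[Dressing matrix]\label{dress}
For each line $\LL$ there is a unique product $D=D_\LL$ of $N$ elementary factors, one at each point of $\La$, such that $D\LL=0$ in $\A^2$. Its kernel in $\A^2$ is $\LL$, and
\begin{equation}\label{proj}
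(\adj D-B)\xi=\Pi_\LL\big((1-B)\xi\big),\qquad\xi\in\C^2 .
\end{equation}
If $\LL^\star=\LL$, then $D^\star=D$.
\end{lem}

\begin{proof}
Let $\LL=\A h$, and let $P$ project onto $h(\mu_1)$. Then $(I+(b_{\mu_1}-1)P)h=b_{\mu_1}h^1$, where $h^1$ is holomorphic and does not vanish on $\La$. Repeating this with $h^1$ and $\mu_2$, and so on, gives $D$.

Now let $D$ be any such product. Each factor has a one-dimensional kernel in $\A^2$, so $\ker D=\LL$. Put $G=\adj D=BD^{-1}$ and write
\[
(1-B)\xi=(G-B)\xi+(I-G)\xi .
\]
Both terms are representatives of the chosen form. The first lies in $\LL$, because $DG=B$. If $f\in\LL$, then $G^{-1}f=Df/B$ has no poles in $\overline{\C_+}$. Since $G$ is unitary on $\R$,
\[
\int_\R\langle f,(I-G)\xi\rangle=\int_\R\langle G^{-1}f,(G^\dagger-I)\xi\rangle=\int_\R\xi^\dagger(G-I)G^{-1}f=0
\]
by Cauchy's theorem. This proves \eqref{proj}, hence uniqueness. The last claim follows from uniqueness.
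\end{proof}

We call $\LL$ a \emph{coordinate line} if each of its blocks is $\A_\mu\ee_1$ or $\A_\mu\ee_2$. Then $D_\LL$ is diagonal. In particular, $D_{\A\ee_1}=\diag(B,1)$ and $D_{\A\ee_2}=\diag(1,B)$.

\subsection{B\"acklund transformation}
Write $D=I+D_1/\la+O(\la^{-2})$ at infinity, and $D'=\partial_\la D$.

\begin{prop}[Iterated BT]\label{BT}
Let $\phi$ be a solution, $\LL_0=\LL_0^\star$ a line, $\LL=\Phi(t,x)\LL_0$ and $D=D_\LL$. There is a solution $\tilde\phi$, unique modulo $2\pi$, whose Lax system is solved by $D\Phi$. It satisfies
\begin{equation}\label{form}
\begin{gathered}
\Sigma_{\tilde\phi}=D(0)\Sigma_\phi D(0)^{-1},\qquad(\partial_+\tilde\phi-\partial_+\phi)\sigma_2=[D_1,\sigma_3],\\
\big(\partial_-\tilde\phi-(-1)^N\partial_-\phi\big)\sigma_2=\big(\Sigma_{\tilde\phi}D'(0)-D'(0)\Sigma_\phi\big)D(0)^{-1}.
\end{gathered}
\end{equation}
Two such transforms, of $\phi_1$ and $\phi_2$ by lines $\LL_1$ and $\LL_2$, satisfy pointwise
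\begin{equation}\label{lip}
|J\tilde\phi_1-J\tilde\phi_2|\le C\big(|J\phi_1-J\phi_2|+\|\Pi_{\LL_1}-\Pi_{\LL_2}\|\big).
\end{equation}
If $\phi=0$ and $\LL$ is a coordinate line, then $J\tilde\phi=0$.
\end{prop}

\begin{proof}
By \eqref{proj}, $D$ has the same regularity in $(t,x)$ as $\Phi$. Let $\LL_0=\A h_0$ and $h=\Phi h_0$. Differentiating $Dh=0$ gives $(\partial_\pm D+DV_\pm)\LL=0$. The columns of $\adj D$ lie in $\LL$, so the rational function
\[
\widetilde V_\pm:=(\partial_\pm D+DV_\pm)\adj D/B
\]
has no poles in $\C_+$. It is skew-Hermitian on $\R$, so it has none in the lower half-plane either. Expanding at $0$ and $\infty$, we find
\[
\widetilde V_+=-\frac{i\la}2\sigma_3+W,\qquad\widetilde V_-=-\frac i{2\la}D(0)\Sigma_\phi D(0)^{-1},
\]
with $W$ independent of $\la$. Since $D^\star=D$, the skew-Hermitian matrix $W$ is real, so $W=-\frac i2\tilde w\sigma_2$. Likewise $D(0)$ is real and orthogonal, with determinant $B(0)=(-1)^N$. Thus $D(0)=e^{-i\vartheta\sigma_2/2}\sigma_3^N$ for a continuous function $\vartheta$.

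Set $\tilde\phi=(-1)^N\phi+\vartheta$, which gives the first identity in \eqref{form}. The invertible matrix $D\Phi\in H^1_\loc\cap C(\R^2)$ solves $\partial_\pm(D\Phi)=\widetilde V_\pm D\Phi$. So $\widetilde V_\pm$ satisfy \eqref{zc} in distributions; that is, $\tilde w=\partial_+\tilde\phi$ and $\tilde\phi$ solves \eqref{sg}. The other two identities are the terms of order $\la^0$ in $\partial_\pm D=\widetilde V_\pm D-DV_\pm$, at $\infty$ and at $0$ respectively. The last two claims follow from \eqref{proj} and \eqref{form}.
\end{proof}

\subsection{Descent and ascent}
A part $\La'$ of a multiset $\La$ is \emph{admissible} if it is finite, symmetric, and contains each of its points with full multiplicity. In the corresponding algebra we put
\[
\LL_\ga(t,x):=\A\,(1,-\ga e^{2i\Theta}).
\]

\begin{prop}[Descent]\label{desc}
Let $\phi$ have data $(\La,\ga,\nu)$, and let $\La'\subset\La$ be admissible. There is a finite-energy solution $\phi^\flat$ with data $(\La\setminus\La',\ga,\nu)$ such that $\phi$ is the BT of $\phi^\flat$ by the line
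\[
\NN:=\Psi^\flat\LL_\ga,\qquad\text{and}\qquad\Psi=D_\NN\Psi^\flat .
\]
There are absolute constants $\varepsilon_0,C$ such that, if $E(\La')\le\varepsilon_0$, then
\begin{equation}\label{small}
\|\phi-\phi^\flat\|_{W^{1,\infty}(\R^2)}+\sup_{t,x,\la}\ima\la\,\|\Psi-\Psi^\flat\|\le CE(\La').
\end{equation}
\end{prop}

\begin{proof}
Work in the algebra of $\La'$, with $B=B_{\La'}$. By \eqref{evol}, $\psi_-=\ga e^{2i\Theta}\psi_+$ in $\A^2$. Let $\phi^\flat$ be the BT of $\phi$ by $\LL=\A\psi_-=\A\psi_+$, and let $D=D_\LL$. By Lemma \ref{jost} and \eqref{herm}, $\Pi_\LL-\Pi_{\A\ee_1}$ is square integrable and tends to zero at $x=-\infty$. The same holds for $\Pi_\LL-\Pi_{\A\ee_2}$ at $+\infty$. Hence $\phi^\flat$ has finite energy by \eqref{lip}, and $D$ tends to $\diag(B,1)$ at $-\infty$ and to $\diag(1,B)$ at $+\infty$.

It follows that $\Psi^\flat=D\Psi/B$. So $a^\flat=a/B$, and the remaining norming constants are unchanged. Next, $\Psi^\flat$ is invertible on $\La'$, so $\NN$ is a line, of the form required in Proposition \ref{BT} by \eqref{evol}. The identity $\Psi=(\adj D)\Psi^\flat$ shows that $\adj D$ annihilates $\NN$. Thus $\adj D=D_\NN$.

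If $E(\La')<8$, then $\La'$ has no imaginary point, so it has an even number of points. Elementary factors are contractions in $\overline{\C_+}$, and
\[
|b_\mu(\la)-1|=\frac{2\ima\mu}{|\la-\bar\mu|},\qquad|b_\mu'(0)|=\frac{2\ima\mu}{|\mu|^2}.
\]
By telescoping, each of $\|D_\NN(0)-I\|$, $\|D_\NN'(0)\|$, $\|(D_\NN)_1\|$ and $\ima\la\,\|D_\NN(\la)-I\|$ is at most $CE(\La')$. Now \eqref{small} follows from \eqref{form}.
\end{proof}

\begin{prop}[Ascent from the vacuum]\label{asc}
For finite symmetric $(\La,\ga)$, the BT of $0$ by $\LL_\ga$ is the only solution with data $(\La,\ga,0)$.
\end{prop}

\begin{proof}
The line $\LL_\ga$ converges exponentially to $\A\ee_2$ at $x=-\infty$ and to $\A\ee_1$ at $+\infty$. So the transform has finite energy, and $\Psi=D_{\LL_\ga}$. Hence $a=B_\La$, and the norming constants are $\ga$. Conversely, remove all eigenvalues from a solution with these data. By \eqref{trace} we get $\phi^\flat=0$, and Proposition \ref{desc} identifies the solution.
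\end{proof}

\begin{lem}[Infinitely many eigenvalues]\label{tail}
Let $(\La,\ga)$ be symmetric with $E(\La)<\infty$.
\begin{enumerate}
\item Let $\La'\subset\La$ be admissible with $E(\La\setminus\La')\le\varepsilon_0$. If $\phi$ has data $(\La,\ga,\nu)$, there is a solution with data $(\La',\ga,\nu)$ whose difference with $\phi$ is at most $CE(\La\setminus\La')$ in $W^{1,\infty}(\R^2)$.
\item There is exactly one solution $S_{\La,\ga}$ with data $(\La,\ga,0)$. For $\La'$ as in (1),
\[
\|S_{\La,\ga}-S_{\La',\ga}\|_{W^{1,\infty}(\R^2)}\le CE(\La\setminus\La').
\]
\end{enumerate}
\end{lem}

\begin{proof}
Exhaust $\La$ by admissible parts $\La'=\La_1\subset\La_2\subset\cdots$. For (1), remove the sets $\La_{n+1}\setminus\La_n$ from $\phi$ one after another. For (2), consider the solutions $S_{\La_n,\ga}$; removing $\La_{n+1}\setminus\La_n$ from $S_{\La_{n+1},\ga}$ gives $S_{\La_n,\ga}$.

In both cases, by \eqref{small}, the differences of consecutive solutions are summable in $W^{1,\infty}(\R^2)$. The limit is a solution, of finite energy by Fatou's lemma. The matrices $\Psi$ converge uniformly in $(t,x)$ and locally uniformly in $\la$. Their limit therefore has the correct behavior as $x\to\pm\infty$, and is the Jost matrix of the limit. So $a$ and the norming constants pass to the limit. Uniqueness in (2) follows from (1) and Proposition \ref{asc}.
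\end{proof}

\section{Solutions without eigenvalues}\label{S4}

\subsection{Statement}
In this section $\phi$ has finite energy and $a=a_\nu$. To $v\in[-\infty,\infty]$ we associate
\[
\rho=\Big(\frac{1-v}{1+v}\Big)^{1/2}\ \text{ if }|v|<1,\qquad\rho=0\ \text{ if }v\ge1,\qquad\rho=\infty\ \text{ if }v\le-1 .
\]

\begin{prop}[Diagonal limits]\label{key}
Let $t_n\to+\infty$ and $x_n/t_n\to v$. Along a subsequence,
\[
\Psi(t_n,x_n)\to\diag(a_{\nu_-},a_{\nu_+})\qquad\text{locally uniformly in }\C_+ .
\]
Here $\nu_\pm\ge0$ and $\nu_-+\nu_+=\nu$, with $\nu_-=\nu$ on $\{|s|>\rho\}$ and $\nu_+=\nu$ on $\{|s|<\rho\}$. If $|v|<1$ and $x_n-vt_n=O(\log t_n)$, then $\nu_-=\nu_+=\nu/2$ on $\{|s|=\rho\}$.
\end{prop}

We recall some classical function theory (see \cite{Gar,RR}). Let $f\not\equiv0$ be holomorphic in $\C_+$, scalar or vector valued, with $|f|\le1$. The greatest harmonic minorant of $-\log|f|$ has the form $\PP\nu[f]+c\ima\la$, with $c\ge0$. In particular,
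\begin{equation}\label{minor}
|f|\le e^{-\PP\nu[f]} .
\end{equation}
The measure $\nu[f]\geq0$ is the vague limit of $-\log|f(s+iy)|\,ds$ as $y\downarrow0$. For scalar functions, $\nu[fg]=\nu[f]+\nu[g]$.

\subsection{Proof of Proposition \ref{key}}
An index $n$ denotes evaluation at $(t_n,x_n)$, and an index $0$ evaluation at $(0,0)$. By Montel's theorem we may assume $\psi_\pm^n\to\psi_\pm^\infty$, and then $\det(\psi_-^\infty,\psi_+^\infty)=a$. Define $\nu_\pm:=\nu[\psi_\pm^\infty]$. These measures are even, since $\Psi^\star=\Psi$.

Let $\ell_+,\ell_-$ be the first and second rows of $\adj\Psi(0,0)$, so that $|\ell_\pm|=|\psi^0_\pm|$. By \eqref{evol},
\begin{equation}\label{main}
a\,e^{i\Theta_n}\Phi_n=\psi_-^n\ell_++e^{2i\Theta_n}\psi_+^n\ell_- .
\end{equation}

\medskip\noindent\textbf{Step 1. The measures $\nu[\psi^0_\pm]$ vanish on $\R\setminus\{0\}$.}
By Lemma \ref{jost}(1), the restriction of $\nu[\psi_\pm(0,x)]$ to $\R\setminus\{0\}$ does not depend on $x$. By \eqref{minor}, its Poisson integral at $i$ is at most $-\log|\psi_\pm(0,x;i)|$, which tends to $0$ as $x\to\pm\infty$.

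\medskip\noindent\textbf{Step 2. Away from the stationary points.}
Let $\Delta\subset\{|\la|>\rho\}$ be a closed upper half-disc centered on $\R$. By \eqref{Theta}, $\ima\Theta_n\ge0$ on $\Delta$ for large $n$, and $\ima\Theta_n\to+\infty$ in its interior.

Put $F_n=e^{i\Theta_n}\Phi_n$. The function $\log\|F_n\|$ is subharmonic and continuous on $\Delta$. It vanishes on the diameter, by unitarity. On the arc, \eqref{main} gives
\[
\log\|F_n(\zeta)\|\le\log2+\PP\nu(\zeta)\le C/\ima\zeta .
\]
For $\la$ in the concentric half-disc of half the radius, the harmonic measure of $\Delta$ has density at most $C\ima\la\ima\zeta$ on the arc. Hence $\log\|F_n(\la)\|\le C\ima\la$ there, uniformly in $n$. Passing to the limit in \eqref{main},
\[
|\psi_-^\infty|\,|\psi_+^0|\le|a|\,e^{C\ima\la}
\]
in the smaller half-disc. Take boundary measures and use Step 1. This gives $\nu_-\ge\nu$ on $\{|s|>\rho\}$. The same argument with $e^{-i\Theta_n}\Phi_n$ gives $\nu_+\ge\nu$ on $\{0<|s|<\rho\}$.

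\medskip\noindent\textbf{Step 3. A Wronskian at the stationary point.}
In Steps 3--5 we assume $0<\rho<\infty$ and $\nu(\{\rho\})>0$. We use the variable $z=(\rho+\la)/(\rho-\la)\in\C_+$, and a prime now means $d/dz$.

For a bounded holomorphic $f$, let $\ty(f)$ be the largest $c$ such that $e^{c\ima z}|f|$ is bounded. If $|f|\le1$, then $\ty(f)=\nu[f](\{\rho\})/(2\pi\rho)$; in particular, the type is additive for products of scalar functions. Put
\[
c=\ty(a),\qquad c_\pm=\ty(\psi_\pm^\infty),\qquad\theta=e^{icz}.
\]
We will prove that
\begin{equation}\label{goal}
c_-+c_+\ge c,\qquad\text{and}\qquad2c_\pm\ge c\ \text{ if }\ x_n-vt_n=O(\log t_n).
\end{equation}

By Step 1, $\ty(\ell_\pm)=0$. Choose a unit column $\xi$ and a unit row $\zeta$ with $\ty(\ell_\pm\xi)=0$ and $\ty(\zeta\psi^\infty_\pm)=c_\pm$. This is possible because each condition excludes only a proper subspace. Define
\[
f_n=(\zeta\psi_-^n)(\ell_+\xi),\qquad g_n=-(\zeta\psi_+^n)(\ell_-\xi).
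\]
These functions are bounded by $1$, and converge to nonzero limits $f_\infty,g_\infty$ of types $c_-,c_+$. The region $\{\ima z\ge1/2\}$ is a bounded disc in the $\la$-plane, at positive distance from $0$. So \eqref{main} gives
\begin{equation}\label{cong}
f_n=e^{2i\Theta_n}g_n+\theta H_n,
\end{equation}
where $H_n$ and $\Theta_n$ are bounded on $\{\ima z\ge1/2\}$, with bounds depending on $n$.

We have
\[
\Theta_n=A_n\frac{z-1}{z+1}+\tilde A_n\frac{z+1}{z-1},\qquad A_n=\frac{\rho(t_n+x_n)}4\simeq t_n,\quad\tilde A_n=\frac{t_n-x_n}{4\rho}\simeq t_n .
\]
With $u=(z-1)/(z+1)$, we get $\Theta_n'=2(A_nu^2-\tilde A_n)/(z-1)^2$. Also $|A_nu^2-\tilde A_n|\ge A_n(\ima u)^2$ and $\ima u=2\ima z/|z+1|^2$. Therefore
\begin{equation}\label{phase}
C^{-1}t_n|z|^{-6}\le|\Theta_n'|\le Ct_n\qquad\text{for }\ima z\ge1 .
\end{equation}
Consider
\[
W_n:=f_n'g_n-f_ng_n'-2i\Theta_n'f_ng_n=(\theta H_n)'g_n-\theta H_ng_n'-2i\Theta_n'\theta H_ng_n ,
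\]
where the second equality comes from \eqref{cong}. Since $\theta'=ic\theta$, the second expression shows that $W_n/\theta$ is bounded on $\{\ima z\ge1\}$. The first expression and Cauchy's estimates give $|W_n|\le Ct_n$ on the line $\ima z=1$. By the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{W}
|W_n|\le Ct_n|\theta|\qquad\text{for }\ima z\ge1,
\end{equation}
with $C$ independent of $n$.

\medskip\noindent\textbf{Step 4. Proof of the first inequality in \eqref{goal}.}
Let $R=\log^2t_n$. The canonical factorization of $f_n$, with zeros $z_j$, gives
\[
\frac{f_n'}{f_n}=\sum_j\frac{2i\ima z_j}{(z-z_j)(z-\bar z_j)}+\frac i\pi\int\frac{d\sigma(s)}{(s-z)^2}+i\kappa,
\qquad\sum_j\frac{\ima z_j}{1+|z_j|^2}+\int\frac{d\sigma}{1+s^2}+\kappa\le C,
\]
with $\sigma,\kappa\ge0$. The bound is uniform in $n$, since $|f_n|$ is bounded below at some fixed point. The same holds for $g_n$.

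From $\{|z|\le R+1,\ \ima z\ge1\}$ remove the discs of radius $t_n^{-1/2}$ centered at the zeros of $f_ng_n$. At most $CR^2$ of these discs meet this region. On the remaining set,
\[
|z-\bar z_j|\gtrsim\frac{1+|z_j|}R,\qquad|z-z_j|\gtrsim\frac{1+|z_j|}{R\,t_n^{1/2}},\qquad|s-z|\gtrsim\frac{1+|s|}R .
\]
Hence, by \eqref{phase}, for large $n$,
\[
|f_n'/f_n|+|g_n'/g_n|\le CR^2t_n^{1/2}\le|\Theta_n'| .
\]
So $|W_n|\ge|\Theta_n'f_ng_n|$ on that set, and \eqref{W} gives $|f_ng_n|\le CR^6|\theta|$ there. The sum of the diameters of the removed discs tends to zero. Thus every point of
\[
Q_n:=\{|z|\le R,\ \ima z\ge2\}
\]
is the center of a circle of radius less than $1$ which avoids them. By the maximum principle,
\begin{equation}\label{prod}
|f_ng_n|\le CR^6|\theta|\qquad\text{on }Q_n .
\end{equation}

We now use the following observation.
\begin{equation}\label{two}
\text{If $|h_n|\le1$ on $\C_+$, $|h_n|\le t_n^C|\theta|$ on $Q_n$, and $h_n\to h$, then $|h|\le|\theta|$.}
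\end{equation}
Indeed, consider $\log|h_n/\theta|$ on the upper half-disc of radius $R$. It is at most $0$ on the diameter and at most $C\log t_n$ on the arc. The arc has harmonic measure $O(1/R)$ at any fixed point, and $\log t_n/R\to0$.

By \eqref{prod} and \eqref{two}, $|f_\infty g_\infty|\le|\theta|$. Hence $c_-+c_+\ge c$.

\medskip\noindent\textbf{Step 5. Proof of the second inequality in \eqref{goal}.}
Assume $x_n-vt_n=O(\log t_n)$. Let $f^\#(z)=\overline{f(-\bar z)}$. This operation preserves types, and $\theta^\#=\theta$. We have
\[
\Theta_n-\Theta_n^\#=-\frac{4z}{z^2-1}(A_n-\tilde A_n),\qquad A_n-\tilde A_n=\frac{1+\rho^2}{4\rho}(x_n-vt_n).
\]
So $\omega_n:=e^{2i(\Theta_n-\Theta_n^\#)}$ satisfies $|\omega_n|^{\pm1}\le t_n^C$ for $\ima z\ge1$.

Put $X_n=f_nf_n^\#$ and $Y_n=g_ng_n^\#$. Multiplying \eqref{cong} by its reflection shows that $(X_n-\omega_nY_n)/\theta$ is bounded on $\{\ima z\ge1\}$. By Phragm\'en--Lindel\"of and by \eqref{prod},
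\[
|X_n-\omega_nY_n|\le t_n^C|\theta|,\qquad|X_n\,\omega_nY_n|\le t_n^C|\theta|^2\qquad\text{on }Q_n .
\]
These bounds on a difference and a product imply $|X_n|+|Y_n|\le t_n^{C'}|\theta|$ on $Q_n$. By \eqref{two}, both $f_\infty f_\infty^\#$ and $g_\infty g_\infty^\#$ have type at least $c$. This proves \eqref{goal}.

\medskip\noindent\textbf{Step 6. Conclusion.}
The measures involved are even and $\nu(\{0\})=0$. So Step 2 and \eqref{goal} give $\nu_-+\nu_+\ge\nu$ on $\R$. By Hadamard's inequality and \eqref{minor},
\[
|a|\le|\psi_-^\infty|\,|\psi_+^\infty|\le e^{-\PP(\nu_-+\nu_+)}\le e^{-\PP\nu}=|a| .
\]
Equality holds throughout. Therefore $\nu_-+\nu_+=\nu$ and $|\psi_\pm^\infty|=|a_{\nu_\pm}|$. The holomorphic vectors $\psi_\pm^\infty/a_{\nu_\pm}$ have constant norm, so they are constant. Lemma \ref{jost}(3) shows that they are $\ee_1$ for the minus sign and $\ee_2$ for the plus sign. The description of $\nu_\pm$ follows from Step 2 and \eqref{goal}. \qed

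\subsection{Decay}

\begin{cor}\label{decay}
If $\phi$ has no eigenvalues, then $\|\vec\phi(t)\|_{\ul}\to0$ as $t\to+\infty$.
\end{cor}

\begin{proof}
Fix $\la=1+i$ and write $\psi_-=(f,g)$. Proposition \ref{key}, applied to arbitrary sequences, gives $\sup_x|g(t,x)|\to0$. Since $|\psi_-|\ge|a|>0$, the function $|f|$ is bounded below for large $t$.

Take any $t_n\to+\infty$ and $x_n\in\R$. Along a subsequence, and modulo $2\pi$, $\vec\phi(t_n,x_n+\cdot)$ converges weakly in $H^1_\loc\times L^2_\loc$ to a state $(\varphi_0,\varphi_1)$ of finite energy. By \eqref{fg}, $f(t_n,x_n+\cdot)$ is bounded in $H^1_\loc$. So we may assume that it converges locally uniformly, to a function without zeros.

The second equation in \eqref{fg} then shows that $r(t_n,x_n+\cdot)\rightharpoonup0$. Taking imaginary and real parts, we get $\sin\varphi_0=0$ and $\varphi_1+\varphi_0'=0$. Since the energy is finite, $\varphi_0$ is a constant in $2\pi\Z$, and $\varphi_1=0$.

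Thus $e^{i\phi(t_n,x_n+\cdot)}\to1$ and $M_\tau\partial_\pm\phi(t_n,x_n+\cdot)\to0$ locally uniformly, for each $\tau$. By \eqref{equi}, $J\phi(t_n,x_n+\cdot)\to0$ in $L^2_\loc$. As $(t_n,x_n)$ was arbitrary, the claim follows.
\end{proof}

\section{Soliton resolution. Proof of Theorem \ref{T1}}\label{S5}

\subsection{Finitely many eigenvalues}\label{fin}
Suppose that $\La$ has $N$ points, and remove them all by Proposition \ref{desc}. Then $\phi$ is the BT of a solution $\phi^\flat$ without eigenvalues by $\NN=\Psi^\flat\LL_\ga$, while $S^+$ is the BT of $0$ by $\LL_{\ga^+}$. In view of \eqref{lip} and Corollary \ref{decay}, it suffices to prove that
\begin{equation}\label{lines}
\lim_{t\to+\infty}\sup_x\|\Pi_\NN-\Pi_{\LL_{\ga^+}}\|=0 .
\end{equation}

Take $t_n\to+\infty$ and $x_n\in\R$. Pass to a subsequence to which Proposition \ref{key} applies, and such that for each $\mu\in\La$ the quotient
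\begin{equation}\label{quot}
(x_n-v(\mu)t_n)/\log t_n
\end{equation}
is either bounded or tends to $\pm\infty$. We have $\Psi^\flat=(I+o(1))\diag(a_{\nu_-},a_{\nu_+})$ as operators on $\A^2$. By \eqref{gap}, we may replace $\NN$ by $\LL_{\ga\delta}$, where $\delta=a_{\nu_+}/a_{\nu_-}$. We compare $\LL_{\ga\delta}$ and $\LL_{\ga^+}$ block by block.

If \eqref{quot} is bounded, then $\rho=|\mu|$, and Proposition \ref{key} gives $\nu_+-\nu_-=\sgn(|\mu|-|s|)\nu$. Hence $\ga\delta=\ga^+$ in $\A_\mu$, and the two blocks are equal.

If \eqref{quot} tends to $\pm\infty$, then by \eqref{Theta},
\[
\|e^{\pm2i\Theta_n}\|_{\A_\mu}\le C(t_n+|x_n|)^Ne^{-2\ima k(\mu)\,|x_n-v(\mu)t_n|}\to0 .
\]
Both blocks then tend to $\A_\mu\ee_1$ (upper sign), or both tend to $\A_\mu\ee_2$ (lower sign). This proves \eqref{lines}.

\subsection{The general case}
Exhaust $\La$ by admissible parts $\La_n$. For large $n$, Lemma \ref{tail} gives a solution with data $(\La_n,\ga,\nu)$ at distance at most $CE(\La\setminus\La_n)$ from $\phi$ in $W^{1,\infty}(\R^2)$. It converges to $S_{\La_n,\ga^+}$ by Subsection \ref{fin}, because the factor in \eqref{gplus} depends only on $\nu$ and $|\mu|$. Using Lemma \ref{tail}(2),
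\[
\limsup_{t\to+\infty}\|\vec\phi(t)-\vec S^+(t)\|_{\ul}\le CE(\La\setminus\La_n)\longrightarrow0\qquad(n\to\infty).
\]

It remains to show that a solution with an eigenvalue $\mu$ does not decay. At each time, \eqref{U} with $\la=\mu$ has a nonzero solution $\chi$ which decays at both ends. The operator $\partial_x+ik\sigma_3$ has an exponentially decaying Green kernel, and $|U+ik\sigma_3|\le C_\mu|J\phi|$. Hence $\|\chi\|_\infty\le C_\mu\|\vec\phi(t)\|_{\ul}\|\chi\|_\infty$, so $\|\vec\phi(t)\|_{\ul}\ge1/C_\mu$ for all $t$. This completes the proof of Theorem \ref{T1}. \qed

\subsection{Proof of Corollary \ref{C1}}
First let $\La$ be finite, and take $(t_n,x_n)$ as in Subsection \ref{fin}. The quotient \eqref{quot} is bounded for at most one value $\rho$ of $|\mu|$. For every other value $\rho'$, the line defining $S_{\La^{\rho'},\ga^{\out}}$ tends to a coordinate line, so $JS_{\La^{\rho'},\ga^{\out}}(t_n,x_n)\to0$. If there is no such $\rho$, the same holds for $JS^+$.

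Otherwise, the blocks of $\LL_{\ga^+}$ tend to $\A_\mu\ee_1$ for $|\mu|>\rho$ and to $\A_\mu\ee_2$ for $|\mu|<\rho$. Let $B_>$ and $B_<$ be the corresponding Blaschke products. By Lemma \ref{dress},
\[
D_{\LL_{\ga^+}}=D^\rho\diag(B_>,B_<)+o(1),
\]
where $D^\rho$ is the dressing matrix of $S_{\La^\rho,\ga^{\out}}$. When $\phi=0$, a diagonal right factor does not change the right sides of \eqref{form}. Hence $JS^+-JS_{\La^\rho,\ga^{\out}}\to0$ at $(t_n,x_n)$. This proves that $S^+-\sum_\rho S_{\La^\rho,\ga^{\out}}$ and its first derivatives tend to zero uniformly in $x$.

In general, the series converges by Lemma \ref{tail}(2) with $\La'=\emptyset$, which applies to all but finitely many terms. Let $\ga^n$ be defined as $\ga^{\out}$, with the products restricted to $\La_n$. For $n\ge m$ and $m$ large, the finite case and Lemma \ref{tail}(2) bound the $\limsup$ in the statement by
\[
CE(\La\setminus\La_m)+C\sum_\rho\|S_{\La_m^\rho,\ga^n}-S_{\La_m^\rho,\ga^{\out}}\|_{W^{1,\infty}(\R^2)} .
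\]
The sum is finite and tends to zero as $n\to\infty$, by \eqref{gap} and \eqref{lip}, since $\ga^n\to\ga^{\out}$ on $\La_m$. Finally let $m\to\infty$. \qed

\subsection{Proof of Proposition \ref{P1}}
Let $\beta=E_0/16$, and let $\La_n$ consist of $n$ copies of each of the points $\pm1+i\beta/n$. Then $E(\La_n)\le E_0$, and $B_{\La_n}\to a_{\nu_0}$ with $\nu_0=2\pi\beta(\delta_1+\delta_{-1})$. The Jost matrix of $S_{\La_n,1}$ at $(0,0)$ is $I+(B_{\La_n}-1)P$, where $P$ projects onto $(1,-1)$. In each of its columns, the entries add up to $1$.

Along a subsequence, and modulo $2\pi$, $\vec S_{\La_n,1}(0)$ converges weakly in $H^1_\loc\times L^2_\loc$ to the data of a finite-energy solution $\phi$. By \eqref{fg}, the columns of the Jost matrices converge locally uniformly in $x$ to solutions of the limiting equations, bounded by $1$. These limits have the form $m_\pm(\la)\psi_\pm$, with $m_\pm$ holomorphic and $|m_\pm|\le1$. Evaluating at $x=0$ gives $|m_\pm|\ge2^{-1/2}$.

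Thus $a=a_{\nu_0}/(m_-m_+)$ has no zeros. Its measure $\nu$ is $\nu_0$ minus a nonnegative absolutely continuous measure. Since $\nu\ge0$ and $\nu_0$ is singular, $\nu=\nu_0$. So $E=E_0$ by \eqref{trace}, and $\phi$ decays by Corollary \ref{decay}.

By \eqref{large} and \eqref{equi}, as $\tau\to\infty$,
\[
4\tau\big(1-\Psi_{11}(t,x;i\tau)\big)=\int_{-\infty}^xe_++o(1)\qquad\text{uniformly in }(t,x).
\]
By Proposition \ref{key}, $\Psi_{11}(t,vt)$ tends to $1$ if $v<0$, and to $a$ if $v>0$. Hence $\int_{-\infty}^{vt}e_+$ tends to $0$ if $v<0$, and to $E_+$ if $v>0$. The reflected solution has no eigenvalues either, and its measure is again supported in $\{\pm1\}$. So the same holds for $e_-$. \qed

\section{Stability of $N$-solitons. Proof of Theorem \ref{T2}}\label{S6}

Constants in this section depend only on $N$ and $\mathcal K$, except in Step 5.

\medskip\noindent\textbf{Step 1. Descent to a small solution.}
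Let $\vec u=(\vec\phi(0)-\vec S(0))/\eta$, and consider the states $\vec S(0)+\varepsilon\vec u$ for complex $|\varepsilon|\le1$. The coefficients $d,q,r$ in \eqref{fg} are bounded holomorphic functions of $\varepsilon$, with values in $L^1,L^2,L^2$. By \eqref{volt}, the corresponding function $a^\varepsilon(\la)$ is holomorphic in $\varepsilon$ and bounded, for $\la$ in compact sets. The energy $E^\varepsilon$ is also holomorphic and bounded.

Fix a circle in $\C_+$, centered on the imaginary axis, which surrounds $\mathcal K$. On it, $|B_{\La_0}|\ge C^{-1}$ and $|a^\varepsilon-B_{\La_0}|\le C|\varepsilon|$. By Rouch\'e's theorem, for $|\varepsilon|\le\varepsilon_1$ the function $a^\varepsilon$ has exactly $N$ zeros $\La^\varepsilon$ inside the circle. Their power sums are bounded holomorphic functions of $\varepsilon$, and so is
\[
h(\varepsilon):=E^\varepsilon+4i\sum_{\mu\in\La^\varepsilon}(\mu-\mu^{-1}).
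\]
For real $\varepsilon$, the set $\La^\varepsilon$ is symmetric, so $h(\varepsilon)=E^\varepsilon-E(\La^\varepsilon)\ge0$ by \eqref{trace}. Also $h(0)=0$. Therefore $h'(0)=0$, and $h(\eta)\le C\eta^2$.

Put $\widetilde\La=\La^\eta$. Newton's identities give the claim about the polynomials. Let $(\La,\ga,\nu)$ be the data of $\phi$, and remove $\widetilde\La$. The resulting solution $\phi^\flat$ has energy $h(\eta)$, so
\begin{equation}\label{eta2}
\sup_t\|J\phi^\flat(t)\|_{L^2}^2\le C\eta^2,\qquad E(\La\setminus\widetilde\La)\le C\eta^2 .
\end{equation}
We set $\widetilde S=S_{\widetilde\La,\ga}$, and work in the algebra of $\widetilde\La$, taking for $\mathcal C$ in \eqref{herm} a slightly larger circle.

\medskip\noindent\textbf{Step 2. Uniform localization.}
Fix $t$. The line $\LL=\LL_\ga$ is the graph of the invertible operator $\Gamma(x)$ of multiplication by $-\ga e^{2i\Theta}$ on $\A$. Let $s_1(x)\ge\dots\ge s_N(x)>0$ be its singular values, and let $P_2=\diag(0,1)$. The singular value decomposition gives
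\[
\varrho(x):=\|(1-\Pi_\LL)P_2\Pi_\LL\|=\max_j\frac{s_j(x)}{1+s_j(x)^2}.
\]
We have $\Gamma(x+y)=e^{2iky}\Gamma(x)$. By \eqref{herm}, $s_j(x+y)\le Ce^{-cy}s_j(x)$ for $y\ge0$, with $c>0$. In particular there is a point $y_j$ with $s_j(y_j)=1$, and
\[
\varrho(x)\le C\sum_je^{-c|x-y_j|},\qquad\|\varrho\|_{L^2}\le C,
\]
uniformly in $t$ and $\ga$.

\medskip\noindent\textbf{Step 3. Ascent, and proof of (1).}
Write
\[
\Psi^\flat=\Psi^\flat_{11}I+(\Psi^\flat_{22}-\Psi^\flat_{11})P_2+\Psi^\flat_{\rm off},
\]
where the last term is the off-diagonal part. Multiplication by a scalar function preserves $\LL$. By Lemma \ref{jost}(2), \eqref{herm} and \eqref{eta2}, $\Psi^\flat=I+O(\eta)$ on $\A^2$ and $\Psi^\flat_{22}-\Psi^\flat_{11}=O(\eta^2)$ on $\A$. So \eqref{gap} gives, for $\NN=\Psi^\flat\LL$,
\[
\|\Pi_\NN-\Pi_\LL\|\le C\eta^2\varrho(x)+C\int_{\mathcal C}\|\Psi^\flat_{\rm off}(t,x;\la)\|\,|d\la| .
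\]
The right side is $O(\eta)$ in $L^2_x$, uniformly in $t$. By \eqref{lip} and \eqref{eta2}, $\sup_t\|J\phi-J\widetilde S\|_{L^2}\le C\eta$. This proves (1).

\medskip\noindent\textbf{Step 4. Proof of (2).}
Take $S_*=S_{\widetilde\La,\ga^+}$. By Lemma \ref{tail}(2) and \eqref{eta2}, $\|S^+-S_*\|_{W^{1,\infty}(\R^2)}\le C\eta^2$, and $S^+=S_*$ if $\La=\widetilde\La$. Now apply Theorem \ref{T1}.

\medskip\noindent\textbf{Step 5. Proof of (3).}
If the points $\mu_j$ of $\La_0$ are distinct, we can label $\widetilde\La$ so that $|\tilde\mu_j-\mu_j|\le C\eta$, respecting the symmetry. The line of $\widetilde S$ consists of the $N$ directions
\[
\zeta_j=\big[1:-e^{i\vartheta_j(t)+2ik(\tilde\mu_j)(x-y_j(t))}\big]\in\C\mathbb P^1 .
\]
By \eqref{Theta}, the real functions $y_j,\vartheta_j$ are affine in $t$, and their slopes are smooth functions of $\tilde\mu_j$.

By \eqref{proj} and \eqref{form}, the value of $J\widetilde S$ at $(t,x)$ is a smooth function $\mathcal F$ of the eigenvalues and of $(\zeta_j)\in(\C\mathbb P^1)^N$. For any choice of distinct eigenvalues, $\mathcal F$ vanishes when all the $\zeta_j$ are coordinate directions. So its derivatives with respect to the eigenvalues are bounded by $C\sum_je^{-c|x-y_j|}$.

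Fix $t$, and move each $\tilde\mu_j$ to $\mu_j$ along a segment, keeping $y_j$ and $\vartheta_j$ fixed. Along this path, $\zeta_j$ has speed at most $C\eta|x-y_j|e^{-c|x-y_j|}$. The endpoint is a state in $\mathcal M_{\La_0}$, and $\mathcal F$ changes by at most
\[
C\eta\sum_j(1+|x-y_j|)e^{-c|x-y_j|}.
\]
This is $O(\eta)$ in $L^2$. Together with (1), it proves (3). \qed

\begin{thebibliography}{99}
\bibitem{AMP} M. A. Alejo, C. Mu\~noz and J. M. Palacios, \emph{On asymptotic stability of the sine-Gordon kink in the energy space}, Comm. Math. Phys. 402 (2023); arXiv:2003.09358.
\bibitem{BKV} R. Badreddine, R. Killip and M. Vi\c san, \emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$}, arXiv:2606.12951.
\bibitem{BLM} D. Bilman, L. Ling and P. D. Miller, \emph{Extreme superposition: rogue waves of infinite order and the Painlev\'e-III hierarchy}, Duke Math. J. 169 (2020); arXiv:1806.00545.
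\bibitem{BM} D. Bilman and P. D. Miller, \emph{General rogue waves of infinite order: exact properties, asymptotic behavior, and effective numerical computation}, arXiv:2408.05390.
\bibitem{CLL} G. Chen, J. Liu and B. Lu, \emph{Long-time asymptotics and stability for the sine-Gordon equation}, arXiv:2009.04260.
\bibitem{CL} G. Chen and J. L\"uhrmann, \emph{Asymptotic stability of the sine-Gordon kink}, arXiv:2411.07004.
\bibitem{DZ} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems. Asymptotics for the MKdV equation}, Ann. of Math. 137 (1993).
\bibitem{DG} A. de Laire and P. Gravejat, \emph{The Sine-Gordon regime of the Landau--Lifshitz equation with a strong easy-plane anisotropy}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.
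\bibitem{Gar} J. B. Garnett, \emph{Bounded Analytic Functions}, Academic Press, 1981.
\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.
\bibitem{HPW} D. B. Henry, J. F. Perez and W. F. Wreszinski, \emph{Stability theory for solitary-wave solutions of scalar field equations}, Comm. Math. Phys. 85 (1982).
\bibitem{HW} A. Hoffman and C. E. Wayne, \emph{Orbital stability of localized structures via B\"acklund transformations}, arXiv:1211.2836.
\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{KT} H. Koch and D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, Publ. Math. IH\'ES 139 (2024); arXiv:2008.13352.
\bibitem{KY} H. Koch and D. Yu, \emph{Asymptotic stability of the sine-Gordon kinks under perturbations in weighted Sobolev norms}, arXiv:2308.07679.
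\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Nonexistence of small, odd breathers for a class of nonlinear wave equations}, Lett. Math. Phys. 107 (2017).
\bibitem{LS} J. L\"uhrmann and W. Schlag, \emph{Asymptotic stability of the sine-Gordon kink under odd perturbations}, Duke Math. J. 172 (2023); arXiv:2106.09605.
\bibitem{MP} C. Mu\~noz and J. M. Palacios, \emph{Nonlinear stability of 2-solitons of the sine-Gordon equation in the energy space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36 (2019); arXiv:1801.09933.
\bibitem{Rem} C. Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011).
\bibitem{RR} M. Rosenblum and J. Rovnyak, \emph{Topics in Hardy Classes and Univalent Functions}, Birkh\"auser, 1994.
\bibitem{ZS} V. E. Zakharov and A. B. Shabat, \emph{Integration of nonlinear equations of mathematical physics by the method of inverse scattering. II}, Funct. Anal. Appl. 13 (1979).
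\end{thebibliography}

\end{document}
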